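\documentclass[10pt,letterpaper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\spinc}{\text{spin}^{c}}
\DeclareMathOperator{\Width}{Width}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{problem}[theorem]{Problem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title{Klein bottles and the projective Seifert realization problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The realization problem asks which Seifert fibered spaces are obtained by Dehn surgery along a knot in $S^3$. For spaces with non-orientable base, the answer is known when there is at most one exceptional fiber. We solve the rest of the non-orientable case, using a periodicity that a Klein bottle imposes on the Heegaard Floer correction terms. Three or more exceptional fibers never occur, and the spaces with two form three infinite families together with three sporadic examples.
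\end{abstract}

\maketitle

\section{Introduction}

Write $S^3_r(K)$ for the result of Dehn surgery with slope $r$ on a knot $K\subset S^3$. Suppose that this manifold is Seifert fibered over a non-orientable surface. Its first homology is cyclic, so the surface is $\R P^2$, and we call the surgery \emph{projective}. The basic example is $4ab$-surgery on the $(2,2ab\pm1)$-cable of the torus knot $T(a,b)$, which has two exceptional fibers, of orders $a$ and $b$. This paper concerns the non-orientable half of the realization problem for Seifert surgeries.

\begin{problem}[Projective realization problem]\label{prob}
Which Seifert fibered spaces over $\R P^2$ are obtained by surgery on a knot in $S^3$? In particular, can such a space have more than two exceptional fibers?
\end{problem}

A space with at most one exceptional fiber and cyclic homology is a lens space or a prism manifold. The realization problem was solved for lens spaces by Greene \cite{Gre13}, and for prism manifolds in the series \cite{BHM20,BNOV21,BNOV22}. All the other spaces are toroidal, and less has been known about them. Miyazaki and Motegi determined the toroidal Seifert surgeries on non-hyperbolic knots \cite{MM97}, and Eudave-Mu\~noz found hyperbolic knots whose projective surgeries have two exceptional fibers \cite{EM02}. Hillman and Howie, who asked when the base orbifold group is normally generated by one element, allowed at most three exceptional fibers and left open the bases $\R P^2(2,b,c)$ \cite{HH13}.

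For coprime $a,b\geq2$ and $p$ coprime to $ab$, let $P(p;a,b)$ be the orientable Seifert space over $\R P^2$ with exceptional fibers of orders $a,b$ and Euler number $p/ab$. Negating $p$ reverses its orientation.

\begin{theorem}\label{thm:main}
A Seifert fibered space with non-orientable base and at least two exceptional fibers is obtained by surgery on a knot in $S^3$ if and only if it is some $P(p;a,b)$ for which one of the following holds, possibly after exchanging $a$ with $b$ and negating $p$.
\begin{enumerate}
\item $p=2ab\pm1$.
\item $p=b(2a+s)/k-bks+\epsilon$. Here $s$ is an integer, $k\geq3$ is an odd divisor of $2a+s$, the sign $\epsilon=\pm1$ satisfies $bks\equiv\epsilon \pmod a$, and
\[
\text{either}\quad |s|=1\text{ and }k<a,\qquad\text{or}\quad |bks-\epsilon|=a.
\]
\item $p=1$, with $a\equiv0\pmod 4$ and $b\equiv a/2\pm1\pmod a$.
\item $(p;a,b)$ is $(3;13,2)$, $(5;19,2)$, or $(13;23,2)$.
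\end{enumerate}
The slope of any such surgery is $\pm4ab$.
\end{theorem}

For instance, over $\R P^2(2,3)$ only $|p|=11$ and $|p|=13$ occur. The space $P(11;5,2)$ belongs to the second family, with $k=3$ and $s=-1$. Together with the work on lens spaces and prism manifolds, Theorem \ref{thm:main} answers Problem \ref{prob}. It classifies the manifolds, and we make no claim to have found all of the knots.

\begin{corollary}\label{cor}
The orbifold $\R P^2(\alpha_1,\dots,\alpha_n)$ with $n\geq2$ is the base of a Seifert surgery on a knot in $S^3$ if and only if $n=2$ and $\gcd(\alpha_1,\alpha_2)=1$.
\end{corollary}

Our strategy comes from DeYeso's work on the Cabling Conjecture for thin knots \cite{DeY21}, which builds on that of Hom, Lidman, and Zufelt \cite{HLZ15}. There an essential sphere makes the Floer homology of a surgery periodic in the $\spinc$ structure. The periodicity is then tested against widths of collections of gradings, and against the knot invariants $V_s$. We replace the sphere by a Klein bottle. This gives periodicity on half of the $\spinc$ structures, which is enough to control the first and second differences of the correction terms for an arbitrary knot. Each difference is a sum of independent contributions from the exceptional fibers, so their widths add.

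Several other ingredients are borrowed. Correction terms in the presence of non-orientable surfaces were studied in \cite{LRS15}, and Floer homology was applied to Klein bottle surgeries in \cite{DeY20}. Lemma \ref{lem:change} is Greene's changemaker argument \cite{Gre13,Gre15}, applied across a rational homology cobordism of the kind used for prism manifolds in \cite{BNOV22}. Our examples start from Berge's simple knots in lens spaces, for which see \cite{Ras07}.

\section*{Organization}

Knots are mirrored when needed so that slopes are positive. We write $\{x\}$ for the fractional part of $x$. The \emph{width} of a function on a finite set is its maximum minus its minimum.

Section \ref{sec:background} collects facts about Seifert spaces and correction terms. Section \ref{sec:differences} proves periodicity and computes differences of correction terms in two ways. Section \ref{sec:initial} uses widths to bound the number of exceptional fibers and to restrict the homology class of the dual knot. Section \ref{sec:remaining} lists the surviving cases, realizes each of them, and proves Theorem \ref{thm:main}.

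\section{Background Material}\label{sec:background}

\subsection{Seifert spaces over $\R P^2$}\label{subsec:seifert}

Let $Y$ be an orientable Seifert space over $\R P^2$ with $n\geq1$ exceptional fibers, of orders $\alpha_i\geq2$, and put $A=\prod\alpha_i$. Then $Y=N\cup M$, where $N$ is the part over a M\"obius band without cone points and $M$ is the part over a disk. On their common torus, let $h$ be a fiber and let $f$ be the boundary of a section of $N$.

The manifold $N$ is the twisted $I$-bundle over the Klein bottle. It also fibers over $D^2(2,2)$, with regular fiber $f$ and exceptional fibers $u,u'$. In $H_1(N)\cong\Z\oplus\Z/2$ we have $2u=2u'=f$ and $u-u'=h$. Filling along $h$ turns $N$ into $S^1\times S^2$, with the core of the filling representing twice a generator, and turns $M$ into a connected sum of lens spaces.

The group $H_1(M)$ is generated by the exceptional fibers $z_i$, subject to $\alpha_iz_i=h$. We have $f=\sum\beta_iz_i$, where the $\beta_i/\alpha_i$ are unnormalized Seifert invariants. The Euler number is $e=\sum\beta_i/\alpha_i$, and $Y$ is determined by $e$ and the classes of the $\beta_i/\alpha_i$ modulo $1$. Reversing $h$ negates every $\beta_i$. Each element of $H_1(Y)$ is uniquely of the form
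\begin{equation}\label{eq:normal}
g=\sum j_iz_i+\eta u'+\eta'h,\qquad 0\leq j_i<\alpha_i,\quad \eta,\eta'\in\{0,1\}.
\end{equation}
So $H_1(Y)$ has order $4A$, and $h$ has order two.

Suppose that $H_1(Y)$ is cyclic. Modulo $h$ the $z_i$ generate $\bigoplus\Z/\alpha_i$, so the $\alpha_i$ are pairwise coprime and $e\neq0$. This direct sum is generated by $2u=f$. It follows that $u$ generates $H_1(Y)/h\cong\Z/2A$, and hence $H_1(Y)$. The elements with $\eta=0$ form the subgroup $2H_1(Y)$.

\subsection{Correction terms}

The correction terms $d(Y,\mathfrak s)$ of a rational homology sphere are additive under connected sum. They are invariant under conjugation and under $\spinc$ rational homology cobordism, and $d/2$ modulo $1$ is a quadratic refinement of the linking form up to sign \cite{OS03a}. If $Y$ bounds a negative definite $X$, then
\begin{equation}\label{eq:definite}
c_1(\mathfrak t)^2+b_2(X)\leq4d(Y,\mathfrak t|_Y)
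\end{equation}
for all $\mathfrak t$ \cite{OS03a}. A connected sum of lens spaces bounds a boundary sum of negative definite linear plumbings. This filling is \emph{sharp}: every $\spinc$ structure on the boundary has an extension that attains equality in \eqref{eq:definite} \cite{OS03b}.

To a knot $K$ are associated integers $V_s\geq0$ with $V_s-V_{s+1}\in\{0,1\}$. They compute the correction terms of surgeries \cite[Proposition 1.6]{NW15}, as follows. For a positive integer $H$, label the $\spinc$ structures on $S^3_{4H}(K)$ by $c\in\Z/4H$. The label is $c$ when there is an extension over the trace whose Chern class evaluates to $2c$ on the capped-off Seifert surface. Adding $1$ to $c$ adds a meridian of $K$, which is the class of the dual knot up to sign. The correction term with label $c$ is
\begin{equation}\label{eq:NW}
D(c)=\frac{c^2}{4H}-\frac14-2V_{2H-|c|},\qquad |c|\leq2H.
\end{equation}

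Every Seifert space $Y$ as in Subsection \ref{subsec:seifert} is an L-space \cite{BGW13}. For an L-space, $d(Y,\cdot)$ is twice the Turaev torsion function, up to an overall sign and an additive constant \cite{Rus04}. The Fourier transform of the torsion function at a non-trivial character $\chi$ of $H_1(Y)$ is the Reidemeister torsion $\tau^\chi(Y)$. We use two standard properties of torsion \cite{Tu02}. Both hold up to sign and multiplication by a homology class, and these ambiguities do not depend on the character.
\begin{itemize}
\item Torsion is multiplicative under gluing along a torus on which the character is non-trivial. In particular, Dehn filling with core $\kappa$ divides it by $1-\chi(\kappa)$ when $\chi(\kappa)\ne1$.
\item The product of a circle $\phi$ with a planar surface having $l$ boundary components has torsion $(1-\chi(\phi))^{l-2}$ when $\chi(\phi)\neq1$.
\end{itemize}

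\section{Klein bottles and differences of correction terms}\label{sec:differences}

For $j\in\Z/\alpha$, represented by $0\leq j<\alpha$, define the sawtooth
\[
\langle j\rangle_\alpha=\frac{2j+1-\alpha}{2\alpha}.
\]
It has mean zero and satisfies $\langle-1-j\rangle_\alpha=-\langle j\rangle_\alpha$.

\begin{lemma}[Periodicity]\label{lem:period}
Let $Y$ be as in Subsection \ref{subsec:seifert}, with $H_1(Y)$ cyclic. After possibly negating all the $\beta_i$, we may identify $\mathrm{Spin}^c(Y)$ affinely with $H_1(Y)$ so that the following hold.
\begin{enumerate}
\item[(a)] The difference $d(g+h)-d(g)$ is $0$ for $g\in2H_1(Y)$, and is $\pm1$ otherwise.
\item[(b)] Put $\bar d(g)=\frac12(d(g)+d(g+h))$. For $g=\sum j_iz_i$ and $x=\sum\langle j_i\rangle_{\alpha_i}$,
\[
\bar d(g+u)-\bar d(g)=x-\frac e4,\qquad \bar d(g+2u)-\bar d(g+u)=x+\frac e4.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The exterior $X$ of $u$ in $Y$ is the union of $M$ and a cable space. The homology of the cable space is freely generated by $u'$ and $h$, and the meridian of $u$ represents $\pm2h$. In multiplicative notation, the torsion of $X$ is
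\[
\frac{1-f}{1-u'}\cdot\frac{(1-h)^{n-1}}{\prod(1-z_i)}
=\frac{(1+u')(1+h)}{1-h^2}\prod\frac{1-h}{1-z_i}
=\frac{1}{1-h^2}\sum g.
\]
The sum runs over the expressions \eqref{eq:normal}, now read in $H_1(X)$. Let $\deg\colon H_1(X)\to\Q$ be the homomorphism with $\deg h=1$, so that $\deg z_i=1/\alpha_i$ and $\deg u'=e/2$.

Let $\chi$ be a non-trivial character of $H_1(Y)$. Substitute $g\mapsto\chi(g)T^{\deg g}$ and let $T\to1$. Since $\sum\chi(g)=0$ and $\chi(u)\ne1$, we obtain
\[
(1-\chi(u))\,\tau^\chi(Y)=\tau^\chi(X)=-\tfrac12\sum\chi(g)\deg g .
\]
Now invert the Fourier transform. For a suitable affine identification, $d(g+u)-d(g)$ equals $\pm\deg g$ plus a constant. Reversing $h$ if necessary makes the sign positive. The differences sum to zero, which fixes the constant:
\begin{equation}\label{eq:step}
d(g+u)-d(g)=\sum\langle j_i\rangle_{\alpha_i}+\left(\eta-\tfrac12\right)\frac e2+\left(\eta'-\tfrac12\right).
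\end{equation}
Averaging over $\eta'$ proves (b).

Let $\delta(g)=d(g+h)-d(g)$. By \eqref{eq:step}, $\delta(g+u)-\delta(g)=(-1)^{\eta'}$. When $\eta=0$, adding $u=u'+h$ changes $\eta'$, and so $\delta(g+2u)=\delta(g)$. Thus $\delta$ is constant on $2H_1(Y)$. This subgroup contains $h$, and $\delta(g+h)=-\delta(g)$, so the constant is zero. Part (a) follows.
\end{proof}

From now on $Y$ is obtained by surgery on a knot, with slope $4A/q$ in lowest terms, and the sign of the $\beta_i$ is chosen as in Lemma \ref{lem:period}. Put $H=Aq$. If $q>1$, then surgery with slope $4H$ on the $(q,4A)$-cable of the knot gives the connected sum of $Y$ with a lens space of order $q$ \cite{Gor83}. So in every case there is a knot $K$ with
\[
Y':=S^3_{4H}(K)=Y\#L_0,
\]
where $L_0$ is a lens space of odd order $q$, or $S^3$ when $q=1$. We use $D$ and $V_s$ for this knot.

The class $h$ is the unique element of order two in $H_1(Y')$, so it acts on labels by adding $2H$. For $0\leq c\leq2H$, formula \eqref{eq:NW} gives
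\[
D(c)-D(c-2H)=c-H+2V_c-2V_{2H-c}.
\]
Comparing parities with Lemma \ref{lem:period}(a), we find that the periodic $\spinc$ structures are those with $c\equiv H\pmod2$. For these,
\begin{equation}\label{eq:Vperiod}
V_c-V_{2H-c}=\frac{H-c}{2},\qquad 0\leq c\leq 2H.
\end{equation}

\begin{lemma}\label{lem:change}
There is an integer $\ell\equiv H\pmod2$ with $1\leq\ell\leq H$, such that $V_{2H-\ell}=0$ and $(\ell+1)^2>3H$.
\end{lemma}

\begin{proof}
Attach a $2$-handle to $Y'\times I$ along $h$, framed by $\partial N$. The new boundary is $(S^1\times S^2)\#L$, where $L$ is a connected sum of lens spaces. Attach a $3$-handle along the non-separating sphere. It runs twice over the $2$-handle, so we obtain a rational homology cobordism $W$ from $Y'$ to $L$ with $H^3(W,Y')\cong\Z/2$. Hence at least half of the $\spinc$ structures on $Y'$ extend over $W$.

Twisting an extension by the dual of the core of the $2$-handle changes it by $h$ on $Y'$, and does not change it on $L$. So a structure that extends satisfies $D(c+2H)=D(c)$. Therefore the structures that extend are exactly those with $c\equiv H\pmod2$.

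Glue together the trace of the surgery, $W$, and the sharp filling of $L$ with its orientation reversed. The result is closed and positive definite, so its intersection lattice is a standard $\Z^\nu$ \cite{Don87}. Let $\Sigma$ be the class of the capped-off Seifert surface. By the previous paragraph $\xi\cdot\Sigma\equiv2H\pmod4$ for every characteristic vector $\xi$. Thus $\Sigma=2\sigma$ for an integer vector $\sigma$ with $\sigma\cdot\sigma=H$. Choose the basis so that $0\leq\sigma_1\leq\dots\leq\sigma_\nu$, and put $\ell=\sum\sigma_i$. Then $1\leq \ell\leq H$ and $\ell\equiv H\pmod 2$.

If $\xi\cdot\sigma=c$ with $|c|\leq2H$, then \eqref{eq:definite} and \eqref{eq:NW} give
\[
8V_{2H-|c|}\leq\xi\cdot\xi-\nu.
\]
For each such $c\equiv H\pmod 2$, sharpness provides a $\xi$ attaining equality. Taking $\xi=(1,\dots,1)$ shows that $V_{2H-\ell}=0$. By monotonicity, every $c\equiv\ell\pmod2$ with $|c|\leq\ell$ is then $\xi\cdot\sigma$ for some $\xi\in\{\pm1\}^\nu$. Equivalently, every integer from $0$ to $\ell$ is a sum of some of the $\sigma_i$. So the partial sums $\ell_i=\sigma_1+\dots+\sigma_i$ satisfy $\sigma_i\leq\ell_{i-1}+1$, and hence $(\ell_i+1)^2\geq(\ell_{i-1}+1)^2+3\sigma_i^2$. Summing over $i$ finishes the proof.
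\end{proof}

\begin{definition}
Let $\bar D(c)=\frac12(D(c)+D(c+2H))$, a function on $\Z/2H$. For $c\equiv H\pmod2$, set
\[
F(c)=\frac{\bar D(c+2)-\bar D(c)}2,\qquad G(c)=\frac{\bar D(c)-2\bar D(c+1)+\bar D(c+2)}2 .
\]
\end{definition}

We first compute these differences from the knot.

\begin{proposition}\label{prop:knot}
For every $c\equiv H\pmod2$,
\[
F(c)\equiv\frac{c+1}{2H}\pmod1,\qquad |F(c)|\leq1-\frac{\ell+1}{2H},\qquad G(c)=\frac1{4H}\pm\frac12 .
\]
\end{proposition}

\begin{proof}
For $0\leq c\leq2H$ we have
\[
\bar D(c)=\frac{(c-H)^2}{4H}+\frac{H-1}4-V_c-V_{2H-c}.
\]
Suppose that $0\leq c\leq2H-2$ and $c\equiv H\pmod 2$. Subtracting two instances of \eqref{eq:Vperiod} gives
\[
(V_c-V_{c+2})+(V_{2H-c-2}-V_{2H-c})=1 .
\]
So of the four unit steps of $V$ involved here, exactly one is a drop. This gives the formula for $G$, and also
\[
F(c)=\frac{c+1}{2H}-(V_{2H-c-2}-V_{2H-c}).
\]
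If the last bracket is $1$, then $V_{2H-c-2}>0$, so $c\geq\ell$ by Lemma \ref{lem:change} and parity. If it is $0$, then $V_c>0$, so $c\leq2H-\ell-2$. The bound on $|F|$ holds in both cases.

Only $c=-1$ remains, with $H$ odd. Here $\bar D(-1)=\bar D(1)$ and $V_{2H-1}=V_{2H}=0$. Thus $F=0$ and $G=\frac1{4H}-\frac12+V_0-V_1$.
\end{proof}

Next we compute them from the fibration. The meridian of $K$ generates $H_1(Y')$, so its component in $H_1(Y)$ is $ku$ for some positive odd $k=2m+1$ coprime to $A$. For $j\in\Z/\alpha_i$ define
\[
F_i(j)=\sum_{t=0}^{k-1}\langle j+t\beta_i\rangle_{\alpha_i},\qquad
G_i(j)=\sum_{t=1}^{m}\bigl(\langle j+t\beta_i\rangle_{\alpha_i}-\langle j-t\beta_i\rangle_{\alpha_i}\bigr).
\]
The labels $c\equiv H\pmod2$ in $\Z/2H$ correspond bijectively to the choices of a tuple $(j_i)\in\prod\Z/\alpha_i$ and a $\spinc$ structure on $L_0$. Adding $2u$ replaces each $j_i$ by $j_i+\beta_i$. Summing $2k$ consecutive steps from Lemma \ref{lem:period}(b), we find
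\begin{equation}\label{eq:split}
F=F_0+\sum_{i=1}^nF_i(j_i),\qquad\text{and, if $q=1$,}\qquad G=\frac e4+\sum_{i=1}^nG_i(j_i+m\beta_i).
\end{equation}
Here $F_0$ is half the difference of the correction terms of $L_0$ along a generator of $H_1(L_0)$. The variables in each sum are independent, so the widths of the summands add.

Let $k_i=2m_i+1$ be the integer with $1\leq k_i<\alpha_i$ and $k\equiv\pm k_i\pmod{2\alpha_i}$. Because the sawtooth has mean zero, replacing $k$ by $k_i$ does not change $G_i$. For the same reason, $\Width(F_i)$ depends only on $\pm k$ and $\pm\beta_i$ modulo $\alpha_i$.

\section{Initial restrictions from widths}\label{sec:initial}

Since $F_i(j+1)-F_i(j)\equiv k/\alpha_i\pmod1$, the values of $F_i$ are distinct and differ by multiples of $1/\alpha_i$. We may therefore write
\[
\Width(F_i)=1+\frac{w_i}{\alpha_i},\qquad w_i\in\Z,\quad w_i\geq-1 .
\]
If $k_i=1$, then $w_i=-1$. In the same way, non-degeneracy of the linking form gives $\Width(F_0)\geq1-1/q$.

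\begin{lemma}\label{lem:two}
If $n\geq2$, then $n=2$ and $q=1$.
\end{lemma}

\begin{proof}
Proposition \ref{prop:knot} and \eqref{eq:split} give
\[
\Bigl(1-\frac1q\Bigr)+\sum\Bigl(1-\frac1{\alpha_i}\Bigr)\leq\Width(F)<2-\frac1H .
\]
The integers $q,\alpha_1,\dots,\alpha_n$ are pairwise coprime. Suppose that at least three of them exceed $1$. Then the left side is at least $2$, unless those integers are exactly $2,3,5$. In that case it equals $2-1/H$.
\end{proof}

\begin{lemma}\label{lem:euler}
Suppose $n=2$. Then one of the $k_i$ equals $1$. Number the fibers so that $k_2=1$, and write $a,b,\beta,k,m,w$ for $\alpha_1,\alpha_2,\beta_1,k_1,m_1,w_1$. Then
\begin{equation}\label{eq:link}
bk^2\beta\equiv1\pmod a,\qquad a-bw>\sqrt{3ab}.
\end{equation}
If $k=1$, then $e=\frac1{ab}\pm2$. If $k\geq3$, then the points $t\beta$ and the points $-t\beta$, for $1\leq t\leq m$, alternate around the circle $\Z/a$, and
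\begin{equation}\label{eq:euler}
e=2+\frac1{ab}-4\left\{\frac{m(m+1)\beta}a\right\}.
\end{equation}
\end{lemma}

\begin{proof}
The jump $G_i(j)-G_i(j-1)$ is $1$ at $j=t\beta_i$ and $-1$ at $j=-t\beta_i$, for $1\leq t\leq m_i$, and it is zero elsewhere. These $2m_i$ points are distinct. By Proposition \ref{prop:knot}, $\Width(G_1)+\Width(G_2)\leq1$. So one $m_i$ vanishes, and the jumps of the other function alternate in sign.

If $m=0$, then $G=e/4$, which gives the stated values of $e$. Otherwise $G_1$ takes two values, has mean zero, and is congruent to $m(m+1)\beta/a$ modulo $1$. Its larger value is therefore $\{m(m+1)\beta/a\}$. Where it takes this value we have $G=\frac1{4ab}+\frac12$, which is \eqref{eq:euler}.

Let $\tilde k$ denote the original integer $k$ of Section \ref{sec:differences}. Adding $2$ to $c$ adds $\tilde k\beta_i$ to $j_i$, so it changes $F$ by $\tilde k^2e$ modulo $1$. By Proposition \ref{prop:knot} this change is $1/ab$ modulo $1$, which gives the congruence in \eqref{eq:link}. Finally,
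\[
\Bigl(1+\frac wa\Bigr)+\Bigl(1-\frac1b\Bigr)=\Width(F)\leq2-\frac{\ell+1}{ab},
\]
and so $a-bw\geq\ell+1>\sqrt{3ab}$.
\end{proof}

The next lemma is arithmetic. Its geometric meaning is that a simple knot in a lens space whose rational genus is small compared with its self-linking number is a torus knot.

\begin{lemma}\label{lem:arith}
Let $1\leq r,s<\alpha/2$ be coprime to $\alpha$, and let $r\beta\equiv s\pmod\alpha$. Let $1+w/\alpha$ be the width of $j\mapsto\sum_{t=0}^{r-1}\langle j+t\beta\rangle_\alpha$. If $w$ is less than the distance from $rs$ to $\alpha\Z$, then $\gcd(r,s)=1$ and $w=rs-r-s$.
\end{lemma}

\begin{proof}
Multiply the function by $\alpha$ and subtract its minimum. This gives $\phi\colon\Z/\alpha\to\Z$, with values in $[0,\alpha+w]$ that are distinct modulo $\alpha$. From the definition:
\begin{itemize}
\item $\phi(j)-\phi(j-1)$ is $r-\alpha$ for $j=-(r-1)\beta,\dots,-\beta,0$, and is $r$ otherwise;
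\item $\phi(j)-\phi(j-\beta)$ is $s-\alpha$ for $j=\beta-s,\dots,\beta-1$, and is $s$ otherwise;
\item $\phi(-1-(r-1)\beta-j)=\alpha+w-\phi(j)$.
\end{itemize}
Let $\Pi=(p_0,\dots,p_{r-1})$ and $\Pi'=(p_0',\dots,p'_{s-1})$ be the values of $\phi$ on the two lists of exceptional $j$. Both contain $0$. The steps of $\Pi$ are $s$ or $s-\alpha$, and those of $\Pi'$ are $r$ or $r-\alpha$. The symmetry of $\phi$ gives
\[
p_i+p_{r-1-i}=w+r,\qquad p'_i+p'_{s-1-i}=w+s .
\]
Since $w<\alpha/2$, all entries lie in $[0,\alpha)$.

Identify a set of integers with its generating series in $T$, and put $S=\sum_jT^{\phi(j)}/(1-T^\alpha)$. This set contains all large integers, and the first two properties of $\phi$ say that
\[
\Pi=(1-T^r)S,\qquad\Pi'=(1-T^s)S .
\]
In particular, $\Pi$ is a complete residue system modulo $r$. These facts are symmetric in $r$ and $s$, so we assume $\delta:=s-r\geq0$.

Let $Q\subset\Pi$ consist of the entries reached by a negative step. If $Q$ is empty, then $\Pi=(0,s,\dots,(r-1)s)$ and the lemma follows. We assume that $Q$ is not empty and seek a contradiction. Put $\mu=|Q|+1$ and $E=w+r+s-\alpha<r$. Then $Q\subset[0,E]$, and $Q$ is invariant under $v\mapsto E-v$. We have
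\begin{equation}\label{eq:R}
R:=(1-T^r)(1-T^s)S=T^{p_0}-T^{\alpha+E-p_0}+(1-T^\alpha)Q .
\end{equation}
There is an identical expression for $R$ in terms of $\Pi'$. Reducing both modulo $T^\alpha-1$ shows that $p_0'=p_0$. It follows that $Q$ is also the set of entries of $\Pi'$ reached by a negative step.

Adding up the steps of $\Pi$ gives
\begin{equation}\label{eq:count}
rs=\mu\alpha-(2p_0-E).
\end{equation}
Since $0\leq p_0\leq w+r$, the number $2p_0-E$ lies in $[-w,\alpha+w]$. By hypothesis it then lies in $(w,\alpha-w)$. In terms of $x=p_0-E$ and $y=s-p_0$, this says
\begin{equation}\label{eq:xy}
2x>\alpha-r-s>\delta,\qquad 2y>\delta .
\end{equation}
In particular $p_0\neq0$, so $0\in Q$ and hence $E\in Q$.

No element $v\in Q$ is the last entry of $\Pi$, since that entry is $\alpha-x-s>E$. The entry following $v$ is non-negative, so it is $v+s$. As $v+s\equiv v+\delta\pmod r$, we conclude that
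\begin{equation}\label{eq:diff}
\delta\text{ is not a difference of two (possibly equal) elements of }Q.
\end{equation}

We claim that $Q$ is an arithmetic progression with difference $x$ or $y$. List $p_0$, then the elements of $Q$ in the order in which they occur in $\Pi$, and then $-x$. Consecutive terms differ by $-\alpha$ modulo $s$. On the circle $\R/s\Z$, both $p_0=E+x$ and $-x\equiv E+y$ lie in the arc $(E,s)$. Let $I\subset[0,E]$ be a gap of $Q$. It contains no point of $Q\cup\{-x\}$, so $I+\alpha$ is a gap of $Q\cup\{p_0\}$. Repeating this translation, we eventually reach a gap with endpoint $p_0$. Hence $I$ has length $x$ or $y$.

The order coming from $\Pi'$ shows that $Q$ is also a segment of an orbit of a rotation of $\R/r\Z$. By the three-gap theorem \cite{Sos58}, its gaps on this circle have at most three lengths, and if there are three, then one is the sum of the others. The gap $(E,r)$ has length $x+y-\delta$. Suppose that $x\neq y$ and that both lengths occur inside $[0,E]$. Then \eqref{eq:xy} and \eqref{eq:diff} show that $x+y-\delta$ is none of $x$, $y$, $x+y$, $|x-y|$. This contradiction proves the claim.

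\smallskip
\noindent\textbf{Case 1: $Q=\{0,x,\dots,(\mu-2)x\}$.} This includes $\mu=2$. Equations \eqref{eq:R} and \eqref{eq:count} become
\[
R=(1-T^{\alpha-x})(1+T^x+\dots+T^{(\mu-1)x}),\qquad rs=\mu(\alpha-x).
\]
As $R$ vanishes at a primitive $s$th root of unity, $s$ divides $\alpha-x$ or $\mu x$. We have $\mu x=p_0+x<2s$. If $\mu x=s$, then $\alpha=(r+1)x$, so $x$ divides both $\alpha$ and $s$. Then $x=1$ and $\alpha=r+1$, which is false. So $s$ divides $\alpha-x$. By \eqref{eq:xy}, $s<\alpha-x<r+s+x<3s$. Therefore $\alpha=2s+x$ and $r=2\mu$, and $x$ is odd.

The second factor of $R$ does not vanish at a primitive $r$th root of unity, so $r$ divides $2s$. This zero of $R$ is simple, so $r$ does not divide $s$. Thus $\delta$ is an odd multiple of $\mu$. Now \eqref{eq:xy} gives $x>\delta$ and $2(\mu-1)x<4\mu+\delta$, and hence $(2\mu-3)\delta<2\mu+2$. The only solution is $\mu=\delta=2$ and $x=3$. Then $s=6$ and $\alpha=15$ are not coprime.

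\smallskip
\noindent\textbf{Case 2: $Q=\{0,y,\dots,(\mu-2)y\}$, with $\mu\geq3$ and $y\neq x$.} Here $s=(\mu-1)y+x$. At a primitive $s$th root of unity $\zeta$,
\[
0=R(\zeta)=(\zeta^{-y}-\zeta^\alpha)(1+\zeta^y+\dots+\zeta^{(\mu-1)y}).
\]
Since $s$ does not divide $\mu y=s+y-x$, it divides $\alpha+y$. By \eqref{eq:xy}, $2s<\alpha+y<r+s+2x+y<4s$. So $\alpha=3s-y$, and \eqref{eq:count} gives $r=3\mu-2$. The first inequality of \eqref{eq:xy} becomes $3\mu-2>(2\mu-3)y$, so either $y=1$, or $y=2$ and $\mu=3$. We also know that $\delta<2y$, and $\delta\notin\{0,y\}$ by \eqref{eq:diff}. This leaves $y=2$, $r=7$, and $\delta$ odd. Then $s$ and $\alpha$ are both even, a contradiction.
\end{proof}

\begin{proposition}\label{prop:torus}
In Lemma \ref{lem:euler}, suppose $k\geq3$. Let $r,s<a/2$ be the positive integers with $r\equiv\pm k$ and $s\equiv\pm k\beta\pmod a$. Then $r$ and $s$ are coprime, and either $\min(r,s)=1$ or $a=brs\pm1$. In particular $rs<a$.
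\end{proposition}

\begin{proof}
By \eqref{eq:link}, $brs=la\pm1$ for some $l\geq1$. Since $b\geq2$, the distance from $rs$ to $a\Z$ is at least $(a-1)/b$, and this exceeds $w$ by \eqref{eq:link}. Lemma \ref{lem:arith} shows that $\gcd(r,s)=1$ and $w=rs-r-s$.

Suppose that $r,s,l\geq2$. Then $w>0$, and
\[
a-bw\leq b\Bigl(r+s-\frac{rs}2\Bigr)+\frac12\leq2b+\frac12 .
\]
But $(a-bw)^2>3ab>3b(a-bw)$, so $a-bw>3b$. This is a contradiction.
\end{proof}

\section{Remaining Cases and Realization}\label{sec:remaining}

\begin{lemma}\label{lem:list}
If $P(p;a,b)$ is obtained by surgery on a knot in $S^3$, then it appears in Theorem \ref{thm:main}.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:euler}. If $k=1$, we are in family (1). Otherwise take $r,s$ from Proposition \ref{prop:torus}, so that $k$ is $r$ or $a-r$.

\smallskip
\noindent\textbf{Case A: $k=r$ or $s=1$.} Then $ks<a$ and $\gcd(k,s)=1$. Write $k\beta=la\pm s$, so that $\gcd(l,k)=1$ and
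\[
\frac\beta a=\frac lk\pm\frac s{ka}.
\]
Since $ks<a$, the points $t\beta/a$ with $|t|\leq m$ have the same cyclic order in $\R/\Z$ as the points $tl/k$. Choose $1\leq v\leq m$ with $vl\equiv\pm1\pmod k$. If $v<m$, then the points with $t=1$ and $t=1+v$ are adjacent, contrary to alternation. So $v=m$, and $l\equiv2\epsilon\pmod k$ for a sign $\epsilon$.

Now give $s$ a sign, so that
\[
\frac{\epsilon\beta}a\equiv\frac2k+\frac s{ka}\pmod1 .
\]
Then $k$ divides $2a+s$, and \eqref{eq:link} reads $bks\equiv\epsilon\pmod a$. By Proposition \ref{prop:torus}, either $|s|=1$ or $|bks-\epsilon|=a$. Next,
\[
\left\{\frac{m(m+1)\epsilon\beta}a\right\}=\frac{k-1}{2k}+\frac{(k^2-1)s}{4ka},
\]
because the two sides agree modulo $1$ and the last term is less than $1/4$ in absolute value. Substituting in \eqref{eq:euler} gives $\epsilon\,abe=b(2a+s)/k-bks+\epsilon$. This is family (2).

\smallskip
\noindent\textbf{Case B: $k=a-r$ and $s\geq2$.} Choose $1\leq v<a/2$ with $v\beta\equiv\pm1\pmod a$. The points $\beta$ and $(1+v)\beta$ are neighbors in $\Z/a$, so alternation forces $v\geq m=(a-r-1)/2$.

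\smallskip
\noindent\textbf{Subcase B1: $r=1$.} Then $a=2m+2$ and $v=m$. Since $v$ is coprime to $a$, the number $m$ is odd. So $4$ divides $a$, and $m^2\equiv1\pmod a$. By \eqref{eq:link}, $b\equiv\beta^{-1}\equiv\pm m\pmod a$. Also $m(m+1)\beta/a=m\beta/2$ has fractional part $1/2$, so $e=1/ab$. This is family (3).

\smallskip
\noindent\textbf{Subcase B2: $r\geq2$.} Now $a=brs\pm1$. Put $x=a-2v$, so that $1\leq x\leq r+1$ and $x\equiv r+1\pmod2$. From $r\equiv\pm sv$ we get $sx\equiv\pm2r\pmod a$. Both $sx$ and $2r$ are less than $a$, so $sx=2r$ or $sx+2r=a$. The first equation would force $s=2$ and $x=r$, which has the wrong parity.

Therefore $brs-1\leq sx+2r\leq s(r+1)+2r$. This is impossible for $b\geq3$. For $b=2$, the number $a$ is odd, so $r$ is even and $s$ is odd, and the inequality reads $(r-1)(s-2)\leq3$. Solving $sx+2r=2rs\pm1$, and then using \eqref{eq:link} and \eqref{eq:euler}, leaves
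\[
\begin{array}{c|c|c|c|c|c}
(r,s)&a&k&m&\beta \bmod a&e\\ \hline
(2,3)&13&11&5&5&-3/26\\
(2,5)&19&17&8&12&5/38\\
(4,3)&23&19&9&18&13/46
\end{array}
\]
These are the three spaces in (4).
\end{proof}

\subsection{Constructing the knots}

One construction covers every case with $k\geq3$.

\begin{lemma}\label{lem:realize}
Let $b\geq2$, let $k=2m+1$ with $3\leq k<a$, and let $bk^2\beta\equiv1\pmod a$. Assume the following.
\begin{enumerate}
\item[(i)] There are coprime $r,s\geq1$ with $r\equiv\pm k$ and $r\beta\equiv\pm s\pmod a$, such that $rs<a$ and either $\min(r,s)=1$ or $a=brs\pm1$.
\item[(ii)] There is $\theta\equiv m\beta/a\pmod1$ with $|\theta|<1$ such that, for $0\leq t<m$, the open arc from $t\beta/a$ to $t\beta/a+\theta$ in $\R/\Z$ contains none of the points $0,\beta/a,\dots,(k-1)\beta/a$.
\end{enumerate}
Then the space $P(p;a,b)$ with Euler number \eqref{eq:euler} is obtained by surgery on a knot in $S^3$.
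\end{lemma}

\begin{proof}
Let $L=U\cup U'$ be the lens space with Heegaard torus $\R^2/\Z^2$, where the meridian of $U$ is $\{0\}\times\R/\Z$ and the meridian of $U'$ is $\rho(t)=(t,t\beta/a)$, for $t\in\R/a\Z$. Join $\rho(0)$ to $\rho(k)$ by an arc in each of the two meridian disks. The union of these arcs is a simple knot $J$.

\smallskip
\noindent\textbf{Step 1: $J$ has an $S^3$ surgery at distance $b$ from its meridian.} Push the arc in $U'$ onto whichever of the two subarcs of $\rho$ has parameter length $r$. Its endpoints are joined by a vertical segment of length $s/a$. Write $\beta/a=l/r\pm s/(ra)$, where $\gcd(l,r)=1$. Since $s/a<1/r$, the vertical segment misses the interior of the subarc. So $J$ is isotopic to a curve on the Heegaard torus that meets the two meridians $r$ and $s$ times.

Its exterior $E_J$ is Seifert fibered over $D^2(r,s)$. In $H_1(E_J)\cong\Z$, the regular fiber $\phi$ represents $rs$, and the meridian $\mu_J$ represents $a$ when suitably oriented. These two slopes meet once. Write $brs=l'a\pm1$, and let $\xi=b\phi-l'\mu_J$. The filling $E_J(\xi)$ is a Seifert homology sphere with fibers of orders $r,s,l'$. One of these orders is $1$, so $E_J(\xi)=S^3$.

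\smallskip
\noindent\textbf{Step 2: a non-orientable band move takes $J$ to a core of $U$.} Fix a small $\varepsilon>0$, and let $B\subset U$ be the ball where the first coordinate lies in $[-\varepsilon,\varepsilon]$. Represent $J$ as $\rho([\varepsilon,k-\varepsilon])$ together with an unknotted proper arc in $B$. By (ii), the band
\[
\{\rho(t)+(0,\tau\theta)\ :\ \varepsilon\leq t\leq m-\varepsilon,\ 0\leq\tau\leq1\}
\]
is embedded. It meets $J$ exactly in its two sides $\rho([\varepsilon,m-\varepsilon])$ and $\rho([m+\varepsilon,2m-\varepsilon])$. These sides are oriented in parallel, so surgery along the band is non-orientable and produces a knot $C$.

The move deletes $2m$ of the $k$ strands outside $B$, leaving one. The rest of $C$ is a single arc in $B$. It consists of the unknotted proper arc and of arcs in $\partial B$, so it is unknotted. Hence $C$ is isotopic to the core of $U$.

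Conversely, $J$ is obtained from $C$ by the dual band. Slide the feet of that band together along $C$. This presents $J$ as the sum, along a short band, of $C$ and the boundary of a M\"obius band in $U\setminus C$. Let $\gamma$ be the core of the M\"obius band. With suitable orientations $J=C+2\gamma$ in $H_1(U)$, so $\gamma=\frac12(\pm k-1)C$ there.

\smallskip
\noindent\textbf{Step 3: the surgery.} Frame $\gamma$ so that the boundary of the M\"obius band is its $(2,1)$-cable. Perform surgery on $\gamma$ with this framing, and $0$-surgery on a small meridian $O$ of $\gamma$. The two surgeries cancel in a solid torus disjoint from $J$, so the pair $(L,J)$ is unchanged.

Now slide both strands of the cable over $\gamma$. This turns $J$ into the connected sum of $C$ with a $(2,\pm1)$-cable $Z$ of a meridian of $O$. Thus $E_J$ is obtained by integral surgery on $\gamma$ from the exterior $X$ of
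\[
C\#Z\subset L\#(S^1\times S^2),
\]
and the meridians of $J$ and $C\#Z$ correspond. The exterior of $Z$ is $N$, with meridian $h$. The exterior of $C$ is $U'$, which is also fibered by meridians. So $X$ is fibered by meridians over a M\"obius band, with one exceptional fiber, whose invariant is $\pm\beta/a$ modulo $1$.

It follows that $Y=X(\xi)$ is Seifert fibered over $\R P^2(a,b)$. By Step 1 it is obtained by integral surgery on a knot in $S^3$, and the dual knot is $\gamma$.

\smallskip
\noindent\textbf{Step 4: the Euler number.} In $H_1(X)/h=H_1(L)\oplus\Z u$, we have $\gamma=u+\frac12(\pm k-1)C$, and a longitude of $C\#Z$ represents $C-2u$. Killing the exceptional fiber of order $a$ kills $C$, and leaves $\gamma=u$ in $\Z/2b$. Killing the fiber of order $b$ kills the longitude, and leaves $\gamma=\pm ku$ in $\Z/2a$. So $k_1=k$ and $k_2=1$.

Apply Lemma \ref{lem:euler} to $Y$. We know that $\beta_1\equiv\pm\beta\pmod a$, and the congruence \eqref{eq:link} selects the positive sign. Hence the Euler number of $Y$ is given by \eqref{eq:euler}.
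\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\begin{proof}
Let $Y$ be a surgery on a knot that is Seifert fibered over a non-orientable base, with $n\geq2$ exceptional fibers. The cyclic group $H_1(Y)$ surjects onto the first homology of the base surface, so that surface is $\R P^2$. By Subsection \ref{subsec:seifert} and Lemma \ref{lem:two}, $Y$ is some $P(p;a,b)$ and the slope is $\pm4ab$. Lemma \ref{lem:list} places it on the list.

For the converse, consider first $4ab$-surgery on the $(2,2ab\pm1)$-cable of $T(a,b)$. The slope has distance two from the cabling slope, so the cable space fills to $N$. The slope that is torsion in $H_1(N)$ is $4ab/4=ab$, which is the fiber slope of the torus knot exterior $M$. So the fibrations of $N$ and $M$ match. In $H_1(M)\cong\Z$, the curves $f$ and $h$ represent $2ab\pm1$ and $ab$. This realizes family (1).

For family (2), apply Lemma \ref{lem:realize} with $\beta=\epsilon(2a+s)/k$. Here $k|s|<a$. Also $\gcd(k,s)=1$, since $k$ divides $2a+s$ and is coprime to $2a$. So (i) holds for the pair $(k,|s|)$. The points $t\beta/a$ with $0\leq t<k$ have the cyclic order of the points $2\epsilon t/k$, in which $t$ and $t+m$ are adjacent. So (ii) holds with $\theta=\epsilon\bigl(-1/k+ms/(ka)\bigr)$.

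For family (3), take $k=a-1$, $\beta=b$, and $(r,s)=(1,a/2-1)$. For the spaces in (4), take the data in the table of Subcase B2. In all of these cases $m\beta\equiv\pm1\pmod a$, so (ii) holds with $\theta=\pm1/a$. The values of \eqref{eq:euler} for families (2)--(4) were computed in the proof of Lemma \ref{lem:list}, and they are the required ones up to sign.
\end{proof}

Corollary \ref{cor} follows, since family (1) contains a space for every coprime pair $a,b\geq2$.

\end{document}
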